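\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\bm}{\mathbf{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\grs}{\mathfrak{g}^{\mathrm{rs}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

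\begin{document}

\title{An Integral Decomposition Theorem for Hessenberg Varieties and Permutation Bases for the Dot Action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brosnan and Chow, and independently Guay-Paquet, proved that the chromatic quasisymmetric function computes the character of the dot action on the cohomology of a regular semisimple Hessenberg variety. We lift this identity of characters to an isomorphism of complexes of sheaves of abelian groups on the space of all matrices: the direct image of $\ZZ$ from the universal Hessenberg family is a direct sum of shifted partial Grothendieck--Springer sheaves. In particular, each integral cohomology group of a regular semisimple Hessenberg variety has a $\ZZ$-basis that is permuted by the dot action, with Young subgroups as stabilizers. We also determine the integral Chow motive of such a variety over any field.

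The proof realizes the Hessenberg family as a critical locus in a moduli space of framed quiver representations, and then varies the stability condition. Its main tool is a wall-crossing formula with integer coefficients, valid for every framed quiver.
\end{abstract}

\section{Introduction}\label{intro}

Let $\bm=(m_1,\dots,m_n)$ be a \emph{Hessenberg function}, that is, a weakly increasing sequence with $i\le m_i\le n$. It determines a graph $G(\bm)$ on $\{1,\dots,n\}$, in which $i<j$ are adjacent when $j\le m_i$. Shareshian and Wachs~\cite{SW} introduced the chromatic quasisymmetric function $X_{G(\bm)}(t)$, which enumerates the proper colorings of this graph by their ascents, and showed that it is symmetric. We can therefore define integers $\mu_{\lambda,i}=\mu_{\lambda,i}(\bm)$ by expanding in elementary symmetric functions:
\begin{equation}\label{eq:mu}
X_{G(\bm)}(t)=\sum_{\lambda\vdash n}\sum_{i\ge 0}\mu_{\lambda,i}\,t^i e_\lambda .
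\end{equation}

The same sequence defines a family of varieties~\cite{DPS}. For $s\in\fg:=\mathfrak{gl}_n(\CC)$, the \emph{Hessenberg variety} $\sH(\bm,s)$ consists of the complete flags $V_\bullet$ in $\CC^n$ with $sV_i\subseteq V_{m_i}$ for all $i$. These are the fibers of a projective morphism $\pi:\sH(\bm)\to\fg$. If $y$ is regular semisimple, then $\sH(\bm,y)$ is smooth, its integral cohomology is free and lies in even degrees, and $S_n$ acts on it by Tymoczko's \emph{dot action}~\cite{Ty}. Brosnan and Chow~\cite{BC} identified this action with the monodromy of $\pi$. Their main theorem, conjectured in~\cite{SW} and also proved by Guay-Paquet~\cite{GP}, is the equality
\begin{equation}\label{eq:BC}
\bigl[\HH^{2i}(\sH(\bm,y),\CC)\bigr]=\sum_{\lambda}\mu_{\lambda,i}\,\bigl[\CC[S_n/S_\lambda]\bigr]
\end{equation}
in the representation ring of $S_n$. Here $S_\lambda$ is the Young subgroup.

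Both sides of~\eqref{eq:BC} have natural integral forms, and both extend to arbitrary matrices. For the right side, let $\tg_\lambda$ be the variety of pairs consisting of a matrix $s$ and an $s$-stable flag
\[
\CC^n=E_0\supset E_1\supset\dots\supset E_\ell=0,\qquad \dim E_{c-1}/E_c=\lambda_c .
\]
Let $\pi_\lambda:\tg_\lambda\to\fg$ be the projection. Over the regular semisimple locus it is a covering with fiber $S_n/S_\lambda$. Our main result says that \eqref{eq:BC} holds over $\ZZ$ and over all of $\fg$.

\begin{theorem}\label{thm:main}
For every Hessenberg function $\bm$, there is an isomorphism
\[
R\pi_*\ZZ\;\cong\;\bigoplus_{\lambda\vdash n}\bigoplus_{i\ge0}\bigl(R\pi_{\lambda*}\ZZ\,[-2i]\bigr)^{\oplus\mu_{\lambda,i}}
\]
in the derived category of sheaves of abelian groups on $\fg$.
\end{theorem}

A decomposition of the same form holds for Hessenberg varieties of partial flags (Theorem~\ref{thm:general}). Theorem~\ref{thm:main} has the following consequences.

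\begin{corollary}\label{cor:main}
Let $y$ be regular semisimple, with centralizer $T$.
\begin{enumerate}
\item For each $i$, there is an isomorphism of $\ZZ[S_n]$-modules
\[
\HH^{2i}(\sH(\bm,y),\ZZ)\cong\bigoplus_\lambda\ZZ[S_n/S_\lambda]^{\oplus\mu_{\lambda,i}} .
\]
\item The $\ZZ[t_1,\dots,t_n]$-module $\HH^*_T(\sH(\bm,y),\ZZ)$ has a homogeneous basis that is permuted by the dot action, with stabilizers conjugate to Young subgroups.
\item For every matrix $s$, we have
\[
\HH^{*}(\sH(\bm,s),\ZZ)\cong\bigoplus_{\lambda,i}\HH^{*-2i}(\pi_\lambda^{-1}(s),\ZZ)^{\oplus\mu_{\lambda,i}} .
\]
If $s$ is regular of Jordan type $\nu$, then the local invariant cycle map $\HH^*(\sH(\bm,s),\ZZ)\to\HH^*(\sH(\bm,y),\ZZ)^{S_\nu}$ is an isomorphism.
\item Let $\Bbbk$ be any field, and let $s\in\mathfrak{gl}_n(\Bbbk)$ have separable characteristic polynomial $f$. Let $Z_\lambda$ be the finite \'etale $\Bbbk$-scheme of factorizations $f=f_1\cdots f_\ell$ with $f_c$ monic of degree $\lambda_c$. Then there is an isomorphism of Chow motives over $\Bbbk$, with integer coefficients,
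\[
h(\sH(\bm,s))\cong\bigoplus_{\lambda,i}\bigl(h(Z_\lambda)\otimes\mathbb{L}^i\bigr)^{\oplus\mu_{\lambda,i}},
\]
where $\mathbb{L}$ is the Lefschetz motive.
\end{enumerate}
\end{corollary}

A statement like (1) cannot be checked on characters, or even one prime at a time. For example, let $L\subset\ZZ^5$ be the $S_5$-lattice of vectors with even coordinate sum. Then $L\otimes\ZZ_p\cong\ZZ_p^5$ for every prime $p$. (For $p=2$, both are the sum of a trivial module and the sum-zero sublattice.) But an equivariant endomorphism of $\ZZ^5$ has determinant $a^4(a+5b)$ with $a,b\in\ZZ$, and this is never $\pm2$. So $L$ is not isomorphic to $\ZZ^5$.

The idea of the proof is as follows. We attach to $\bm$ a framed quiver with a potential. Each dimension vector $d$ and generic stability parameter $\theta$ then give, by vanishing cycles, a complex $F^\theta(d)$ on $\fg$. For positive $\theta$ this is the direct image of $\ZZ$ from a Hessenberg family. We move $\theta$ in a straight line to a distinguished chamber, the \emph{attractor chamber} of $d$. At each wall the complex loses a direct summand built from smaller dimension vectors. What remains at the end is either zero or a shift of a single $R\pi_{\lambda*}\ZZ$.

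The main difficulty is to split off these summands over $\ZZ$, where neither the decomposition theorem of~\cite{BBD} nor the Krull--Schmidt theorem is available. Theorem~\ref{thm:wall} does this for an arbitrary framed quiver. We add arrows until the wall-crossing becomes a flop between two small resolutions, remove them again with a torus action, and then lift idempotents.

Section~\ref{prelim} sets up notation. Section~\ref{swall} proves the wall-crossing formula. Section~\ref{squiver} constructs the complexes $F^\theta(d)$, and Section~\ref{sattr} studies the attractor chamber. Section~\ref{sdot} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\subsection{Previous work}
The Stanley--Stembridge conjecture~\cite{SS}, which amounts to $\sum_i\mu_{\lambda,i}\ge0$, was proved by Hikita~\cite{Hi}. The stronger inequality $\mu_{\lambda,i}\ge0$ was proved in a recent preprint of OpenAI~\cite{OA}, which deduces Corollary~\ref{cor:main}(1) with complex coefficients. Combined with the support theorems of B\u{a}libanu--Crooks~\cite{BaC} and Precup--Sommers~\cite{PS}, it also gives Theorem~\ref{thm:main} with complex coefficients. These are the closest earlier results. Permutation bases, including equivariant ones, have been constructed over $\CC$ in special cases~\cite{HPT,CHL,CP}. Hessenberg varieties of partial flags were studied birationally by Kiem and Lee~\cite{KL}.

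We do not use the results of~\cite{Hi,OA}, and we use~\eqref{eq:BC} only to identify the multiplicities. Our strategy is nevertheless indebted to~\cite{OA}. That paper proves positivity by wall-crossing in a quantum torus, with essentially the skew form that appears below, and identifies the relevant theta functions with the help of a support argument. Section~\ref{sattr} is a geometric counterpart of that step. Attractor flows and broken lines come from~\cite{KS,GHKK}, and their relation to framed quiver moduli from~\cite{Bri}.

Davison and Meinhardt~\cite{DM} developed, with rational coefficients, the method of decomposing sheaves on coarse moduli spaces before taking vanishing cycles. Our smallness estimate is a variant of those in~\cite{MR,Re}. The splitting by a torus action follows Karpenko~\cite{Ka} and Brosnan~\cite{Bro}. For Grassmannian flips, an integral formula is due to Jiang~\cite{Ji}.

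\subsection{Remaining questions}
The isomorphism in Theorem~\ref{thm:main} depends on choices, and we do not obtain a closed formula for a permutation basis. Our argument also needs smooth moduli spaces. It does not prove Haiman's conjecture~\cite{Ha}, which concerns the rational intersection cohomology of singular Lusztig varieties (see~\cite{BHL}).

\section{Preliminaries}\label{prelim}

\subsection{General notation}
Varieties are complex unless we say otherwise. We write $D(X)$ for the bounded derived category of sheaves of abelian groups on $X$, in the analytic topology, whose cohomology is algebraically constructible with finitely generated stalks. Its $\Hom$ groups are finitely generated, and its idempotents split. From now on, direct images and tensor products are derived. We put
\[
\sG_\lambda:=\pi_{\lambda*}\ZZ\in D(\fg),
\]
and write $\grs$ for the regular semisimple locus. Vectors are compared coordinatewise, and $\be_i$ is the $i$th unit vector.

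\subsection{Hessenberg families}\label{families}
Fix $n\ge1$ and $V=\CC^n$. We allow Hessenberg functions $\bm=(m_1,\dots,m_r)$ of any length $r$, so that $i\le m_i\le r$. Given $d=(d_1,\dots,d_{r-1})\in\NN^{r-1}$, we always set $d_0=0$ and $d_r=n$, and we call $d$ \emph{monotone} if $d_0\le d_1\le\dots\le d_r$. Define
\[
\sH(\bm,d):=\{(s,\,V_1\subseteq\dots\subseteq V_r=V):\ \dim V_i=d_i,\ sV_i\subseteq V_{m_i}\},
\]
with projection $\pi_d$ to $\fg$. If $d$ is monotone, this is a vector bundle over a partial flag variety. Otherwise it is empty. The family $\sH(\bm)$ is the case $r=n$, $d_i=i$.

We say that $\bm$ is \emph{connected} if $m_i>i$ for all $i<r$. Every family $\sH(\bm,d)$ comes from a connected function. Indeed, if $m_i=i<r$, insert a new index $i'$ between $i$ and $i+1$, and set $d_{i'}=d_i$, $m_i=i'$ and $m_{i'}=i+1$. This does not change the family, and it reduces the number of such indices~$i$.

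\subsection{Framed quivers}\label{framed}
Let $Q$ be a finite quiver with vertex set $I\sqcup\{\infty\}$. A representation is \emph{unframed} if its space at $\infty$ is $0$, and \emph{framed} if that space is $\CC$. Its dimension vector, in $\NN^I$, records the other vertices. The framed representations of dimension $d$ form a vector space $R(d)$, on which $G(d)=\prod_{i\in I}\GL_{d_i}$ acts.

For representations $A$ and $B$, put
\[
\langle A,B\rangle:=\sum_{i\to j}\dim A_i\dim B_j-\sum_{i\in I}\dim A_i\dim B_i ,
\]
where the first sum runs over all arrows. For $E$ framed of dimension $d$ and $U$ unframed of dimension $\gamma$, put
\begin{equation}\label{eq:k}
k_d(\gamma):=\langle U,E\rangle-\langle E,U\rangle .
\end{equation}
This is an integral linear function of $\gamma$, and $k_{d+j\gamma}(\gamma)=k_d(\gamma)$.

Let $\theta\in\QQ^I$, viewed as a linear function on dimension vectors. A framed representation is \emph{$\theta$-semistable} if $\theta\le0$ on its nonzero unframed subrepresentations and $\theta\ge0$ on its nonzero unframed quotients. It is \emph{$\theta$-stable} if these inequalities are strict. An unframed representation is $\theta$-semistable if $\theta$ vanishes on it and is $\le0$ on its subrepresentations. Up to sign these are King's conditions~\cite{Ki}, with weight $-\theta(d)$ at $\infty$.

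We recall the following from~\cite{Ki}. Semistable representations have Jordan--H\"older filtrations with stable factors. The semistable locus in $R(d)$ has a good quotient $M^\theta(d)$, projective over the affine quotient $M^0(d)$, whose points correspond to direct sums of stable representations. The same holds in the unframed case. The group $G(d)$ acts freely on stable framed representations. The stable locus in the moduli space is smooth, and irreducible if nonempty. Its dimension is $\langle E,E\rangle$ at a framed representation $E$, and $\langle U,U\rangle+1$ at an unframed representation $U$.

We call $\theta$ \emph{generic} for $d$ if $\theta(\gamma)\ne0$ whenever $0\ne\gamma\in\NN^I$ and $\gamma\le d$. Then $M^\theta(d)$ is smooth, and depends only on the chamber of $\theta$ in the complement of these hyperplanes.

\subsection{Vanishing cycles}
For a regular function $f$ on $X$ and $A\in D(X)$, let $\varphi_fA$ be the restriction of $R\Gamma_{\{\operatorname{Re}f\le0\}}A$ to $f^{-1}(0)$, extended by zero. This functor commutes with proper direct images, and $\varphi_0A=A$. If $X$ is smooth, then $\varphi_f\ZZ$ is supported on the critical locus of $f$. We write $(f\boxplus g)(x,y)=f(x)+g(y)$.

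\begin{lemma}[Massey]\label{lem:TS}
Let $f$ and $g$ be regular functions on $X$ and $Y$, and let $A\in D(X)$ and $B\in D(Y)$. If $\varphi_{f-v}A=0$ for all $v\ne0$, then
\[
\varphi_{f\boxplus g}(A\boxtimes B)\cong\varphi_fA\boxtimes\varphi_gB .
\]
\end{lemma}

\begin{proof}
The main theorem of~\cite{Ma}, which allows integer coefficients, identifies the restriction of the left side to $f^{-1}(v)\times g^{-1}(-v)$ with $\varphi_{f-v}A\boxtimes\varphi_{g+v}B$. By hypothesis, only $v=0$ contributes.
\end{proof}

\section{Wall-crossing with integer coefficients}\label{swall}

\subsection{Statement}
In this section $Q$ is any quiver as in \S\ref{framed}.

\begin{definition}
A \emph{wall} for $d$ consists of a primitive vector $\delta\in\NN^I$ and parameters $\theta^-,\theta^0,\theta^+$ such that
\[
\theta^-(\delta)<\theta^0(\delta)=0<\theta^+(\delta),
\]
and such that all three parameters have the same nonzero sign on each dimension vector $\gamma\le d$ outside $\NN\delta$.
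\end{definition}

Fix a wall, and put $k=k_d(\delta)$. A framed representation of dimension $d$ is $\theta^+$-stable if and only if it is $\theta^0$-semistable and has no nonzero unframed subrepresentation with dimension in $\NN\delta$. For $\theta^-$, replace subrepresentations by quotients. Whenever $j\delta\le d$, the same data form a wall for $d-j\delta$, with the same $k$. For these $j\ge0$, set
\[
M_j^\pm=M^{\theta^\pm}(d-j\delta),\qquad X_j=M^{\theta^0}(d-j\delta),\qquad P_j^\pm=p^\pm_{j*}\ZZ ,
\]
where $p_j^\pm:M_j^\pm\to X_j$ is the natural projective morphism. It is an isomorphism over the stable locus $X_j^{\st}$. Let $U_j$ be the moduli space of $\theta^0$-semistable unframed representations of dimension $j\delta$. Direct sum defines a finite morphism~\cite[Lemma~2.1]{MR}
\[
\sigma_j:X_j\times U_j\to X_0 .
\]

\begin{theorem}\label{thm:wall}
If $k\ge0$, then there are complexes $K_j\in D(U_j)$ such that
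\[
P_0^+\cong P_0^-\oplus\bigoplus_{j\ge1}\sigma_{j*}(P_j^-\boxtimes K_j).
\]
If moreover $\delta=\be_i$, there is no loop at $i$, and $1\le k\le d_i$, then $U_k$ is a point and $K_k$ can be taken to be a shift of $\ZZ$.
\end{theorem}

Passing to dual representations reverses the arrows, exchanges the two sides of the wall, and changes the sign of $k$. So for $k\le0$ the decomposition holds with $+$ and $-$ exchanged. The proof of the theorem uses three lemmas.

\subsection{Smallness}

\begin{lemma}\label{lem:small}
Assume $k\ge0$, and put $D=\dim R(d)-\dim G(d)$. If $X_0^{\st}$ is empty, then so is $M_0^-$. In general, $X_0\setminus X_0^{\st}$ has a stratification such that, for each stratum $i_T:T\to X_0$,
\begin{equation}\label{eq:small}
\begin{aligned}
\mathcal{H}^a(i_T^*P_0^-)&=0\quad\text{for }a\ge D-\dim T,\\
\mathcal{H}^a(i_T^!P_0^-)&=0\quad\text{for }a\le D-\dim T.
\end{aligned}
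\end{equation}
The same holds with coefficients in $\FF_p$. If $k=0$, then $P_0^+\cong P_0^-$.
\end{lemma}

\begin{proof}
A point $x\notin X_0^{\st}$ is a sum $E\oplus T_1\oplus\dots\oplus T_N$ of $\theta^0$-stable representations, where $E$ is framed, the $T_a$ are unframed, and $N\ge1$. Each $T_a$ has dimension in $\NN\delta$, so $\langle T_a,T_b\rangle=\langle T_b,T_a\rangle$. The constructible set $S$ of points with the same list of dimension vectors satisfies
\[
\dim S\le\langle E,E\rangle+\sum_a\langle T_a,T_a\rangle+N .
\]

A point of $M_0^-$ over $x$ has no nonzero unframed quotient with dimension in $\NN\delta$, so $E$ is the top factor of its Jordan--H\"older filtration. Fix one of the finitely many orders of the other factors. The representations in question can then be written in block triangular form with fixed diagonal blocks. Consider the subgroup of $G(d)$ of block triangular matrices that are scalar on each $T_a$ and the identity on $E$. It preserves this form, and it acts freely on the stable representations. Hence the fiber over $x$, if nonempty, has dimension
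\[
f\le\sum_{a<b}\langle T_b,T_a\rangle+\sum_a\langle E,T_a\rangle-N .
\]
Expanding $D=\langle x,x\rangle$, and using $k\ge0$, we get
\begin{equation}\label{eq:estimate}
D-\dim S-2f\ \ge\ N+\sum_a\bigl(\langle T_a,E\rangle-\langle E,T_a\rangle\bigr)\ \ge\ N>0 .
\end{equation}

If $M_0^-$ is nonempty, then it is smooth of dimension $D$, and \eqref{eq:estimate} forces $X_0^{\st}\ne\varnothing$. Choose a Whitney stratification adapted to $p_0^-$ that refines the sets $S$. The first line of~\eqref{eq:small} follows from~\eqref{eq:estimate} and proper base change. The second follows because $P_0^-[D]$ is Verdier self-dual.

The conditions~\eqref{eq:small} determine an extension of the constant sheaf on $X_0^{\st}$ up to isomorphism~\cite[Proposition~2.1.9]{BBD}. If $k=0$, then they hold for $P_0^+$ as well, so $P_0^+\cong P_0^-$.
\end{proof}

\subsection{Torus actions}

\begin{lemma}\label{lem:BB}
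Let $\CC^*$ act on a smooth quasi-projective variety $M$ so that $\lim_{\tau\to0}\tau x$ exists for every $x$. Let $f:M\to X$ be an invariant morphism whose restriction $f_Z$ to each fixed component $Z$ is proper. Then
\[
f_*\ZZ\cong\bigoplus_Z f_{Z*}\ZZ[-2c_Z],
\]
where $c_Z$ is the codimension of the attracting set of $Z$.
\end{lemma}

\begin{proof}
The attracting sets are affine bundles over the fixed components~\cite{BB}. Order the components $Z_1,Z_2,\dots$ by their weights in an equivariant projective embedding, and call the attracting sets $A_1,A_2,\dots$. Then $O_t=A_1\cup\dots\cup A_t$ is open, and $A_t$ is closed in $O_t$.

Write $Z=Z_t$. Let $\Gamma$ be a resolution of the closure in $M\times_XZ$ of the graph of $A_t\to Z$, chosen to be an isomorphism over the graph. The map $\Gamma\to M$ is proper, because $f_Z$ is. Pullback along $\Gamma\to Z$, followed by the Gysin map for $\Gamma\to M$, gives a morphism
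\[
\psi_t:f_{Z*}\ZZ[-2c_Z]\to f_*\ZZ .
\]
Over $O_t$, the map $\Gamma\to M$ is the inclusion of $A_t$. Also $(f|_{A_t})_*\ZZ=f_{Z*}\ZZ$. So $\psi_t$, followed by restriction to $O_t$, is the first map in the Gysin triangle
\[
f_{Z*}\ZZ[-2c_Z]\to(f|_{O_t})_*\ZZ\to(f|_{O_{t-1}})_*\ZZ\xrightarrow{+1}.
\]
By induction on $t$, the sum of $\psi_1,\dots,\psi_t$ induces an isomorphism onto $(f|_{O_t})_*\ZZ$.
\end{proof}

\subsection{Direct summands}

\begin{lemma}\label{lem:summand}
Assume $k\ge0$. Let $L_j\in D(U_j)$ for $j\ge0$, and put
\[
A_j=\sigma_{j*}(P_j^-\boxtimes L_j),\qquad A=\bigoplus_jA_j .
\]
Then every direct summand of $A$ is isomorphic to $\bigoplus_j\sigma_{j*}(P_j^-\boxtimes K_j)$, for some direct summands $K_j$ of the $L_j$.
\end{lemma}

\begin{proof}
Discard the indices with $M_j^-=\varnothing$. For the others, Lemma~\ref{lem:small} lets us choose $x_j\in X_j^{\st}$. Define $\iota_j:U_j\to X_0$ by $\iota_j(u)=\sigma_j(x_j,u)$. By the Jordan--H\"older theorem, each point of $\sigma_j(X_j^{\st}\times U_j)$ has exactly one preimage under $\sigma_j$, and none under $\sigma_{j'}$ for $j'>j$. Therefore
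\begin{equation}\label{eq:iota}
\iota_j^*A_j=L_j,\qquad \iota_j^*A_{j'}=0\quad(j'>j).
\end{equation}
Let $p$ be a prime, and let a bar denote the tensor product with $\FF_p$. Constructible complexes over $\FF_p$ form a Krull--Schmidt category.

\emph{Step 1: if $B$ is a direct summand of $\bar A_j$ with $\iota_j^*B=0$, then $B=0$.}
For each $u\in U_j$, the pullback of $\bar A_j$ to the connected variety $X_j^{\st}\times\{u\}$ is constant. So $B$ vanishes on all of $\sigma_j(X_j^{\st}\times U_j)$.

Suppose $B\ne0$. Choose a smooth irreducible Zariski open subset $S$ of its support on which all stalks of $B$ are nonzero. The natural map $i_S^!B\to i_S^*B$ is then an isomorphism. Since $\sigma_j$ is finite, we can shrink $S$ so that each connected component $S'$ of $\sigma_j^{-1}(S)$ lies in $T\times U_j$, for some stratum $T$ of $X_j\setminus X_j^{\st}$.

The map $i_S^!\bar A_j\to i_S^*\bar A_j$ is the direct image under $\sigma_j$ of the maps
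\[
i_{S'}^!(\bar P_j^-\boxtimes\bar L_j)\to i_{S'}^*(\bar P_j^-\boxtimes\bar L_j).
\]
Each of these factors through the restriction to $S'$ of
\[
\bigl(i_T^!\bar P_j^-\to i_T^*\bar P_j^-\bigr)\boxtimes\mathrm{id}_{\bar L_j}.
\]
By~\eqref{eq:small} and the K\"unneth formula, this last map is zero on the cohomology of every stalk. The same is therefore true of $i_S^!\bar A_j\to i_S^*\bar A_j$, and of its direct summand $i_S^!B\to i_S^*B$. This is a contradiction.

\emph{Step 2: a nilpotent ideal.}
Put $\mathcal{E}=\End(A)$, and write its elements as matrices $(f_{jj'})$. Let
\[
\mathcal{E}_0=\prod_j\End(L_j),\qquad \mathcal{N}_0=\{f\in\mathcal{E}:\iota_j^*f_{jj}=0\text{ for all }j\}.
\]
By~\eqref{eq:iota}, $\mathcal{E}_0$ is a subring of $\mathcal{E}$, and $\mathcal{E}=\mathcal{E}_0\oplus\mathcal{N}_0$ as groups. We claim that the two-sided ideal $\mathcal{N}$ generated by $\mathcal{N}_0$ is nilpotent.

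Step~1 and~\eqref{eq:iota} show that $\bar A_j$ and $\bar A_{j'}$ have no common indecomposable summand when $j\ne j'$. Step~1 also shows that the kernel of $\iota_j^*$ on $\End(\bar A_j)$ contains no nonzero idempotent, so this kernel is a nilpotent ideal. Hence $\mathcal{N}$ maps into the Jacobson radical of $\End(\bar A)$.

The triangle $A\xrightarrow{p}A\to\bar A$ shows that $\mathcal{E}/p\mathcal{E}$ embeds in $\End(\bar A)$. So the image of $\mathcal{N}$ in $\mathcal{E}/p\mathcal{E}$ is nilpotent. Choose $t$ larger than the number of generators of the abelian group $\mathcal{E}$. Then $\mathcal{N}^t\subseteq p\mathcal{E}$ for every prime $p$, and so $\mathcal{N}^t$ is finite. Let $h$ be its exponent. By the Chinese remainder theorem, some power of $\mathcal{N}$ lies in $h\mathcal{E}$. That power annihilates $\mathcal{N}^t$, which proves the claim.

\emph{Step 3: lifting idempotents.}
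The map $\mathcal{E}_0\to\mathcal{E}/\mathcal{N}$ is surjective with nilpotent kernel. So each idempotent $e\in\mathcal{E}$ is congruent modulo $\mathcal{N}$ to an idempotent $e_0\in\mathcal{E}_0$. The two are conjugate by the unit $ee_0+(1-e)(1-e_0)$. The image of $e_0$ has the required form.
\end{proof}

\subsection{Proof of the wall-crossing formula}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Since $\delta$ is primitive, there are $u,v\in\NN^I$ with $(u-v)\cdot\delta=k$. Form a quiver $\widetilde Q$ by adding $u_i$ new arrows $\infty\to i$ and $v_i$ new arrows $i\to\infty$, for each $i\in I$. Our wall is also a wall for $\widetilde Q$, and for $\widetilde Q$ the number $k_d(\delta)$ is zero. Let $\widetilde X$ be the moduli space of $\theta^0$-semistable framed representations of $\widetilde Q$ of dimension $d$. By Lemma~\ref{lem:small}, the direct images of $\ZZ$ from the two sides of the wall are isomorphic on $\widetilde X$.

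Consider the representations of $\widetilde Q$ whose restriction to $Q$ is $\theta^0$-semistable. They form a union of nonvanishing loci of semi-invariants, so their quotient is an open subset $\widetilde X^\circ\subseteq\widetilde X$. Forgetting the new arrows maps $\widetilde X^\circ$ to $X_0$. Let $\widetilde M^\pm$ be the preimage of $\widetilde X^\circ$ in the moduli space for $\theta^\pm$, and let $f^\pm:\widetilde M^\pm\to X_0$ be the composite. Then
\begin{equation}\label{eq:flop}
f^+_*\ZZ\cong f^-_*\ZZ .
\end{equation}

Let $\CC^*$ scale the new arrows. Limits as $\tau\to0$ exist in $\widetilde X^\circ$, and so they exist in $\widetilde M^\pm$ by properness. A fixed point is a representation with a grading in which the space at $\infty$ and the old arrows have degree $0$, while the new arrows have degree $1$. Its restriction to $Q$ is a sum $\bigoplus_wx_w$ of $\theta^0$-semistable representations, where $x_0$ is framed and the others have dimension in $\NN\delta$.

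In $\widetilde M^+$, the sum of the $x_w$ with $w\ne0,-1$ is an unframed subrepresentation, so it is zero. The new arrows can then be nonzero only from $x_{-1}$ to $\infty$. Let $Q^+$ be the quiver formed by the arrows of $Q$ within $I$ and the new arrows into $\infty$. We regard $x_{-1}$, with these arrows, as a framed representation of $Q^+$.

In a representation of this graded form, the largest unframed subrepresentation with dimension in $\NN\delta$ is again graded. So the representation is $\theta^+$-stable exactly when $x_0$ and $x_{-1}$ are $\theta^+$-stable, for $Q$ and $Q^+$ respectively. The fixed components are thus the nonempty products $M_j^+\times N_j^+$, where $N_j^+$ is the space $M^{\theta^+}(j\delta)$ for $Q^+$. This space is projective over the space $M^{\theta^0}(j\delta)$ for $Q^+$. The latter is $U_j$, because $\theta^0(\delta)=0$ and no arrow of $Q^+$ leaves $\infty$.

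Dually, the fixed components of $\widetilde M^-$ are the nonempty products $M_j^-\times N_j^-$, where $N_j^-$ is defined using $\theta^-$ and the new arrows out of $\infty$. On both sides $N_0^\pm$ is a point. The attracting set of $M_0^\pm$ is open, since it contains every point whose restriction to $Q$ is $\theta^\pm$-stable.

Applying Lemma~\ref{lem:BB} to~\eqref{eq:flop} gives
\begin{equation}\label{eq:both}
P_0^+\oplus\bigoplus_{j\ge1}\sigma_{j*}(P_j^+\boxtimes L_j^+)\ \cong\ P_0^-\oplus\bigoplus_{j\ge1}\sigma_{j*}(P_j^-\boxtimes L_j^-),
\end{equation}
where $L_j^\pm$ is a shift of the direct image of $\ZZ$ under $N_j^\pm\to U_j$. In particular, $P_0^+$ is a summand of the right side. By Lemma~\ref{lem:summand}, it is isomorphic to $\bigoplus_{j\ge0}\sigma_{j*}(P_j^-\boxtimes K_j)$, with $K_0$ equal to $0$ or $\ZZ$. If $P_0^-\ne0$, then $X_0^{\st}$ is nonempty, and the stalk at a stable point shows that $K_0=\ZZ$. This proves the first assertion.

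For the second, take $u=k\be_i$ and $v=0$. Then $N_j^+$ is empty for $j\ge1$, so \eqref{eq:both} is already the desired formula. Each $U_j$ is a point, and $N_j^-$ is the Grassmannian of $j$-dimensional quotients of $\CC^k$. In particular, $N_k^-$ is a point.
\end{proof}

\section{The Hessenberg quiver}\label{squiver}

\subsection{The potential}
Let $\bm$ be a connected Hessenberg function of length $r$, and put $I=\{1,\dots,r-1\}$. We consider vector spaces $V_i$ of dimension $d_i$ for $i\in I$, together with the fixed space $V_r=V$, and linear maps
\[
a_i:V_i\to V_{i+1},\qquad b_i:V_i\to V_{m_i},\qquad c_i:V_{m_{i+1}}\to V_i\qquad(i\in I).
\]
These are the framed representations of a quiver $Q$ without loops, once a map to or from $V=\CC^n$ is regarded as $n$ arrows to or from $\infty$.

Let $A_i:V_{m_i}\to V_{m_{i+1}}$ be the composite of the maps $a_j$ between these two spaces. For $s\in\fg$ put $b_r=s$, and define
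\begin{equation}\label{eq:W}
W=\sum_{i\in I}\tr\bigl(c_i(A_ib_i-b_{i+1}a_i)\bigr).
\end{equation}
This function is $G(d)$-invariant, so it is defined on $\fg\times M^\theta(d)$ for every $\theta$.

\begin{definition}
For $\theta$ generic for $d$, put
\[
F^\theta(d):=\pr_!\,\varphi_W\ZZ\in D(\fg),
\]
where $\pr:\fg\times M^\theta(d)\to\fg$ is the projection.
\end{definition}

\subsection{The positive chamber}

\begin{proposition}\label{prop:positive}
Suppose $\theta_i>0$ for all $i$. Then the critical locus of $W$ is $\sH(\bm,d)$, embedded by taking the $a_i$ to be the inclusions, the $b_i$ to be the restrictions of $s$, and $c_i=0$. The complex $\varphi_W\ZZ$ is a shift of the constant sheaf on this locus. Hence $F^\theta(d)$ is a shift of $\pi_{d*}\ZZ$.
\end{proposition}

\begin{proof}
Here stability means that there is no nonzero unframed subrepresentation. Differentiating $W$ in $c_i$ and in $b_{i+1}$, we find that a critical point satisfies
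\[
A_ib_i=b_{i+1}a_i\quad(i<r),\qquad a_ic_i=c_{i+1}A_{i+1}\quad(i<r-1).
\]
Let $q_i:V_i\to V$ be the composite of the maps $a_j$. Iterating these relations gives
\[
q_{m_i}b_i=sq_i,\qquad q_ic_i=a_{r-1}c_{r-1}q_{m_{i+1}} .
\]
So the kernels of the $q_i$ form an unframed subrepresentation. Thus, at a stable critical point, every $a_i$ is injective. Conversely, every representation with injective $a_i$ is stable.

The open subset of $\fg\times M^\theta(d)$ on which the $a_i$ are injective is a vector bundle, with fiber coordinates $c$, over the smooth variety $B$ of triples $(s,V_\bullet,b)$ in which $V_\bullet$ is a flag in $V$. Let $\rho$ be its rank. The function $W$ is the pairing with the section $\xi=(A_ib_i-b_{i+1}a_i)_i$ of the dual bundle.

For a fixed flag, $\xi$ is linear in $(b_1,\dots,b_r)$. It is also surjective, since one can solve successively for $b_2,\dots,b_r$. So $\xi$ is transverse to the zero section, and its zero locus is $\sH(\bm,d)$. This identifies the critical locus.

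Near that locus, $W=z_1\xi_1+\dots+z_\rho\xi_\rho$ in suitable coordinates, with $B=\{z=0\}$. In this model, the inclusion $\{\operatorname{Re}W>0\}\subseteq\{z\ne0\}$ is a homotopy equivalence. Hence the globally defined map
\[
\ZZ_B[-2\rho]=R\Gamma_B\ZZ\to R\Gamma_{\{\operatorname{Re}W\le0\}}\ZZ
\]
is an isomorphism along $\sH(\bm,d)$.
\end{proof}

\subsection{Crossing a wall}
We call a crossing of a wall for $d$ \emph{descending} if it goes from $\theta^+$ to $\theta^-$ and $k_d(\delta)\ge0$, or if it goes from $\theta^-$ to $\theta^+$ and $k_d(\delta)\le0$.

\begin{proposition}\label{prop:cross}
For a descending crossing from $\theta$ to $\theta'$, there are bounded complexes $C_j$ of finitely generated abelian groups such that
\[
F^\theta(d)\cong F^{\theta'}(d)\oplus\bigoplus_{j\ge1}F^{\theta'}(d-j\delta)\otimes C_j .
\]
If $\delta=\be_i$ and $k=k_d(\be_i)$ satisfies $1\le k\le d_i$, then $C_k$ can be taken to be a shift of $\ZZ$.
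\end{proposition}

\begin{proof}
We treat $\theta=\theta^+$; the other case is the same. Since $p_j^\pm$ is proper,
\[
F^{\theta^\pm}(d-j\delta)=\pr_!\,\varphi_W(\ZZ_\fg\boxtimes P_j^\pm).
\]
The function $W$ has weight one for the action of $\CC^*$ that scales the $c_i$, so it has no nonzero critical value on $\fg\times M_j^-$. Hence $\varphi_{W-v}(\ZZ_\fg\boxtimes P_j^-)=0$ for $v\ne0$.

The pullback of $W$ to $(\fg\times X_j)\times U_j$ is $W\boxplus W_0$, where $W_0$ is given by~\eqref{eq:W} with $V_r=0$. In particular, $W_0$ does not involve $s$. Now apply $\pr_!\,\varphi_W(\ZZ_\fg\boxtimes-)$ to Theorem~\ref{thm:wall}. As $\sigma_j$ is finite, Lemma~\ref{lem:TS} and the K\"unneth formula give the result, with $C_j=R\Gamma_c(U_j,\varphi_{W_0}K_j)$. In the last assertion, $U_k$ is a point and $W_0=0$, so $C_k=K_k$.
\end{proof}

\section{The attractor chamber}\label{sattr}

\subsection{Moving to the attractor}
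Given $d$, choose a rational $\epsilon>0$ with $\epsilon\sum_{i\in I}d_i<1$, and put
\[
\theta_d:=-k_d+\epsilon\,(1,\dots,1),\qquad F^{\mathrm{att}}(d):=F^{\theta_d}(d).
\]
For a nonzero dimension vector $\gamma\le d$, the number $\theta_d(\gamma)$ is positive if $k_d(\gamma)\le0$, and negative otherwise. In particular, $\theta_d$ is generic for $d$.

\begin{proposition}\label{prop:flow}
For any $\theta$ generic for $d$, the complex $F^\theta(d)$ is the direct sum of $F^{\mathrm{att}}(d)$ and finitely many complexes $F^{\theta'}(d')\otimes C$. Here $d'\le d$ and $d'\ne d$, the parameter $\theta'$ is generic for $d'$, and $C$ is a bounded complex of finitely generated abelian groups.
\end{proposition}

\begin{proof}
After a small change of $\theta$ within its chamber, the segment from $\theta$ to $\theta_d$ crosses one wall at a time. A crossing from $\theta^+$ to $\theta^-$ has $\theta_d(\delta)<0$, so $k_d(\delta)>0$. A crossing from $\theta^-$ to $\theta^+$ has $\theta_d(\delta)>0$, so $k_d(\delta)\le0$. Thus every crossing is descending, and Proposition~\ref{prop:cross} applies.
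\end{proof}

\subsection{A vanishing theorem}
For $1\le p\le r$, let $l(p)$ be the largest $j$ with $m_j<p$, or $0$ if there is none. The indices $j$ with $m_j=i$ are those with $l(i)<j\le l(i+1)$. Counting the arrows into and out of the vertex $i$ therefore gives
\begin{equation}\label{eq:ki}
k_d(\be_i)=d_{i+1}-d_{i-1}+d_{m_i}-d_{m_{i+1}}+d_{l(i)}-d_{l(i+1)}=\kappa_i-\kappa_{i+1},
\end{equation}
where
\[
\kappa_p:=(d_{m_p}-d_p)-(d_{p-1}-d_{l(p)}).
\]

\begin{definition}
The vector $d$ is \emph{terminal} if it is monotone and $\kappa_p\ge0$ for all $1\le p\le r$.
\end{definition}

We will show that $F^{\mathrm{att}}(d)=0$ unless $d$ is terminal. For $i\in I$, define
\[
R_id:=d+\max\{k_d(\be_i),0\}\,\be_i .
\]

\begin{lemma}\label{lem:sweep}
If $F^{\mathrm{att}}(d)\ne0$, then $R_{i_t}\cdots R_{i_1}d$ is monotone for all $t\ge0$ and all distinct $i_1,\dots,i_t\in I$.
\end{lemma}

\begin{proof}
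For $J\subseteq I$, call a pair $(d',J)$ \emph{good} if there is a parameter $\eta$, positive on $J$ and zero on $I\setminus J$, with a neighborhood $\Omega$ such that $F^\theta(d')\ne0$ for all $\theta\in\Omega$ that are generic for $d'$. Such a neighborhood meets the positive chamber, so $d'$ is then monotone by Proposition~\ref{prop:positive}. The pair $(d,\varnothing)$ is good by Proposition~\ref{prop:flow}. It thus suffices to show that, if $(d',J)$ is good and $i\notin J$, then $(R_id',J\cup\{i\})$ is good.

Obtain $\eta'$ from $\eta$ by changing the $i$th coordinate to a small positive number. Put $k=k_{d'}(\be_i)$. If $k\le0$, then $R_id'=d'$, and $\eta'$ has the required property.

If $k>0$, put $d''=d'+k\be_i$, so that $k_{d''}(\be_i)=k$. Let $\theta$ be generic for $d''$ and close to $\eta'$. Follow the path $\theta-\tau k_{d''}$, from $\tau=0$ until just after the $i$th coordinate becomes zero. This path stays in $\Omega$, provided that $\eta'_i$ is small and $\theta$ is close enough to $\eta'$. After a small change of $\theta$, it crosses one wall for $d''$ at a time.

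Since the path has direction $-k_{d''}$, all these crossings are descending. The last one has $\delta=\be_i$. By Proposition~\ref{prop:cross}, a shift of $F^{\theta'}(d')$ is a summand of $F^\theta(d'')$, where $\theta'\in\Omega$ is the endpoint of the path. Hence $F^\theta(d'')\ne0$.
\end{proof}

\begin{theorem}\label{thm:vanish}
If $F^{\mathrm{att}}(d)\ne0$, then $d$ is terminal.
\end{theorem}

\begin{proof}
Fix $p$, and put $d'=R_1R_2\cdots R_{p-1}d$. By Lemma~\ref{lem:sweep}, both $d$ and $d'$ are monotone. The vector to which $R_i$ is applied has coordinates $d_j$ for $j\le i$ and $d'_j$ for $j>i$. Since $m_i>i$ and $l(i+1)\le i$, formula~\eqref{eq:ki} gives
\[
d'_i-d'_{i+1}\ \ge\ (d_i-d_{i-1})+(d'_{m_i}-d'_{m_{i+1}})+(d_{l(i)}-d_{l(i+1)})
\]
for $1\le i<p$. Summing over these $i$, we get
\[
d'_1-d'_p\ \ge\ d_{p-1}+d'_{m_1}-d'_{m_p}-d_{l(p)} .
\]
As $d'_j=d_j$ for $j\ge p$, this says that $\kappa_p\ge d'_{m_1}-d'_1\ge0$.
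\end{proof}

\subsection{Terminal dimension vectors}

\begin{lemma}\label{lem:terminal}
If $d$ is terminal, then $\sH(\bm,d)=\tg_\lambda$ for a partition $\lambda$ of $n$. Moreover, $\kappa_p=0$ whenever $d_p>d_{p-1}$.
\end{lemma}

\begin{proof}
Put $g_1=r$ and $g_{c+1}=l(g_c)$, stopping at $g_{\ell+1}=0$. We claim that, for $1\le c\le\ell$,
\[
d_{m_{g_c}}=d_{g_c},\qquad d_{g_c-1}=d_{g_{c+1}},\qquad\kappa_{g_c}=0 .
\]
The first equality is trivial for $c=1$. For each $c$ it implies the other two, because $d$ is monotone and $\kappa_{g_c}\ge0$. The second equality implies the first for $c+1$, because $g_{c+1}\le m_{g_{c+1}}<g_c$. This proves the claim.

So $d$ jumps only at the indices $g_c$. The conditions defining $\sH(\bm,d)$ say exactly that each $V_{g_c}$ is $s$-stable. Put $\lambda_c=d_{g_c}-d_{g_{c+1}}$. For $c<\ell$ and $p=g_{c+1}+1$, the definition of $l$ and the connectedness of $\bm$ give
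\[
p<g_c\le m_p\le m_{g_c},\qquad g_{c+2}\le l(p)<g_{c+1}.
\]
Hence $\lambda_c-\lambda_{c+1}=\kappa_p\ge0$. So $\lambda$ is a partition once its zero parts are discarded.
\end{proof}

\begin{lemma}\label{lem:survive}
Let $d$ be terminal, with $\sH(\bm,d)=\tg_\lambda$, and let $y\in\grs$. Then the cohomology of the stalk $F^{\mathrm{att}}(d)_y$ has rank at least $|S_n/S_\lambda|$.
\end{lemma}

\begin{proof}
Let $(s,V_\bullet)\in\sH(\bm,d)$ with $s\in\grs$, and regard it as a representation as in Proposition~\ref{prop:positive}. We first show that it is $\theta_d$-stable. It has no nonzero unframed subrepresentation. Its unframed quotients of dimension $\gamma\neq0$ correspond to the flags $V'_\bullet$ of dimension $d-\gamma$ with
\[
V'_i\subseteq V_i,\qquad V'_r=V,\qquad sV'_i\subseteq V'_{m_i}.
\]
These flags form a projective scheme. Since each $V_i$ is $s$-stable, the torus centralizing $s$ acts on it. If it is nonempty, it therefore contains a fixed flag $V'_\bullet$, whose members are sums of eigenlines of $s$.

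For an eigenline $L$, let $p(L)$ and $p'(L)$ be the first indices at which $L$ lies in $V_\bullet$ and in $V'_\bullet$. Then
\[
\gamma=\sum_L\ \sum_{p(L)\le i<p'(L)}\be_i .
\]
By~\eqref{eq:ki} and Lemma~\ref{lem:terminal},
\[
k_d(\gamma)=\sum_L\bigl(\kappa_{p(L)}-\kappa_{p'(L)}\bigr)=-\sum_L\kappa_{p'(L)}\le0 .
\]
So $\theta_d(\gamma)>0$, as required.

Thus $\pi_\lambda^{-1}(\grs)$ lies in the critical locus of $W$ on $\grs\times M^{\theta_d}(d)$. By Proposition~\ref{prop:positive}, it is the open part of that locus on which all $a_i$ are injective, and $\varphi_W\ZZ$ is a shifted constant sheaf on it. It is also closed, being finite over $\grs$. Hence a shift of $\sG_\lambda$ is a direct summand of $F^{\mathrm{att}}(d)$ over $\grs$.
\end{proof}

\section{The dot action over the integers}\label{sdot}

\subsection{The decomposition}

\begin{theorem}\label{thm:general}
For every Hessenberg function $\bm$ and every monotone $d$, the complex $\pi_{d*}\ZZ$ is a finite direct sum of complexes $\sG_\lambda[-2i]$, with $\lambda\vdash n$ and $i\ge0$.
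\end{theorem}

\begin{proof}
By \S\ref{families}, we may assume that $\bm$ is connected. Let $\mathscr{C}$ be the class of complexes isomorphic to $\bigoplus_\lambda\sG_\lambda\otimes C_\lambda$, where the $C_\lambda$ are bounded complexes of finitely generated abelian groups. The stalk of $\sG_\lambda$ at a point $y\in\grs$ is a free abelian group of rank $|S_n/S_\lambda|$. So a member of $\mathscr{C}$ with zero stalk at $y$ is zero.

We show, by induction on $\sum_{i\in I} d_i$, that $F^\theta(d)\in\mathscr{C}$ for all $d\in\NN^I$ and all generic $\theta$. By Proposition~\ref{prop:flow}, it is enough to treat $F^{\mathrm{att}}(d)$. By Theorem~\ref{thm:vanish}, we may assume that $d$ is terminal.

Apply Proposition~\ref{prop:flow} with $\theta$ positive. Using Proposition~\ref{prop:positive}, Lemma~\ref{lem:terminal} and the induction hypothesis, we obtain
\[
\sG_\lambda[-2\rho]\cong F^{\mathrm{att}}(d)\oplus B,\qquad B\in\mathscr{C},
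\]
for some $\rho$. The cohomology of $B_y$ is a summand of a free abelian group, and it has rank zero by Lemma~\ref{lem:survive}. So $B_y=0$, and therefore $B=0$. Thus $F^{\mathrm{att}}(d)$ is a shift of $\sG_\lambda$, which completes the induction.

By Proposition~\ref{prop:positive}, we now have $\pi_{d*}\ZZ\cong\bigoplus_\lambda\sG_\lambda\otimes C_\lambda$. Taking stalks at $s=0$ shows that $\HH^*(C_\lambda)$ is a graded summand of the cohomology of a partial flag variety. So it is free and lies in nonnegative even degrees. Hence $C_\lambda$ is a sum of complexes $\ZZ[-2i]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} with $r=n$ and $d_i=i$, and let $\mu'_{\lambda,i}$ be the number of summands $\sG_\lambda[-2i]$. On $\grs$, the complex $\sG_\lambda$ is the local system with monodromy $\ZZ[S_n/S_\lambda]$. The monodromy of $\pi$ is the dot action~\cite{BC}, so \eqref{eq:BC} holds with $\mu'$ in place of $\mu$. The characters of the modules $\CC[S_n/S_\lambda]$ are linearly independent. Hence $\mu'=\mu$.
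\end{proof}

\subsection{Cohomology}

\begin{proof}[Proof of Corollary~\ref{cor:main}(1)--(3)]
Part (1) follows by restricting Theorem~\ref{thm:main} to $\grs$. The first assertion of (3) follows by taking stalks.

For (2), put $Y=\sH(\bm,y)$. Since $\HH^*(Y,\ZZ)$ is free and even, $\HH^*_T(Y,\ZZ)$ is free over $\ZZ[t_1,\dots,t_n]$, and $\HH^{2i}_T(Y,\ZZ)\to\HH^{2i}(Y,\ZZ)$ is surjective. The kernel has an $S_n$-stable filtration with quotients
\[
\ZZ[t_1,\dots,t_n]_j\otimes\HH^{2i-2j}(Y,\ZZ),\qquad j\ge1,
\]
where the subscript is the polynomial degree. By (1), these are permutation lattices.

The first cohomology of a finite group with coefficients in a permutation lattice is zero, by Shapiro's lemma. So every $S_\lambda$-invariant class in $\HH^{2i}(Y,\ZZ)$ has an $S_\lambda$-invariant lift. Lift one element from each orbit of the basis in (1) in this way, and take the orbits of the lifts. The result is a basis, by the graded Nakayama lemma.

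It remains to prove the second assertion of (3). For $A\in D(\fg)$, the local invariant cycle map is the restriction
\[
\mathcal{H}^i(A)_s\to\varinjlim_{\Omega\ni s}\HH^0\bigl(\Omega\cap\grs,\mathcal{H}^i(A)\bigr).
\]
It is natural in $A$, so it suffices to show that it is an isomorphism for $A=\sG_\lambda$. Near a regular matrix $s$, the map $\pi_\lambda$ is finite. Its source is a complex manifold, so connected open sets remain connected when a proper analytic subset is removed. Both sides therefore vanish for $i\ne0$, and for $i=0$ both are the group of integer-valued functions on $\pi_\lambda^{-1}(s)$. Finally, the local monodromy group at $s$ is conjugate to $S_\nu$ by~\cite[\S8]{BC}.
\end{proof}

\subsection{Motives}

\begin{proof}[Proof of Corollary~\ref{cor:main}(4)]
The families $\sH(\bm)$ and $\tg_\lambda$ are defined over $\ZZ$. They are smooth over $\ZZ$ and projective over $\mathfrak{gl}_n$. Let $q:\mathscr{X}\to\mathfrak{gl}_n$ and $q':\mathscr{X}'\to\mathfrak{gl}_n$ be any two of them, and let $\mathscr{Z}$ be their fiber product.

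Stratify $\mathscr{Z}$ by the relative position of the two flags. Each stratum is a vector bundle over a $\GL_n$-orbit of pairs of flags. So the Bruhat decomposition paves $\mathscr{Z}$ by affine spaces over $\ZZ$. The closures of the cells span the Chow group of $\mathscr{Z}_\QQ$, and they form a basis of the Borel--Moore homology of $\mathscr{Z}(\CC)$. Hence, with integer coefficients throughout,
\[
\mathrm{CH}_*(\mathscr{Z}_\QQ)\cong\HH_*^{\mathrm{BM}}(\mathscr{Z}(\CC),\ZZ)\cong\bigoplus_i\Hom(q_*\ZZ,q'_*\ZZ[i]).
\]
The second isomorphism is given by duality and base change. Under these identifications, composition of correspondences over $\mathfrak{gl}_n$ becomes composition of morphisms. (See~\cite[\S8.6]{CG} and~\cite[\S2]{CH}; the arguments there apply to integer coefficients.)

It follows that the isomorphism of Theorem~\ref{thm:main} and its inverse come from mutually inverse matrices of integral correspondences, defined over the field $\QQ$. Specialization~\cite[\S20.3]{Fu} and extension of scalars preserve compositions and diagonals. So such matrices exist over every field $\Bbbk$.

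Over the matrices with separable characteristic polynomial, $\pi$ is smooth in every characteristic~\cite[Theorem~2.1]{BHL}, and $\pi_\lambda$ is finite \'etale. Gysin restriction to the fibers over $s$ therefore gives mutually inverse matrices of correspondences between smooth projective $\Bbbk$-schemes. Finally, $\pi_\lambda^{-1}(s)=Z_\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaC} A. B\u{a}libanu and P. Crooks, \emph{Perverse sheaves and the cohomology of regular Hessenberg varieties}, arXiv:2004.07970.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

\bibitem{Bri} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. 4 (2017).

\bibitem{Bro} P. Brosnan, \emph{On motivic decompositions arising from the method of Bia{\l}ynicki-Birula}, Invent. Math. 161 (2005).

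\bibitem{BC} P. Brosnan and T. Y. Chow, \emph{Unit interval orders and the dot action on the cohomology of regular semisimple Hessenberg varieties}, Adv. Math. 329 (2018).

\bibitem{BHL} P. Brosnan, J. Hong and D. Lee, \emph{Hessenberg character}, arXiv:2611.06852.

\bibitem{CHL} S. Cho, J. Hong and E. Lee, \emph{Permutation module decomposition of the second cohomology of a regular semisimple Hessenberg variety}, arXiv:2107.00863.

\bibitem{CP} S. Cho and S. Park, \emph{Permutation module decomposition of the cohomology of Hessenberg varieties associated with lollipop graphs}, arXiv:2607.03284.

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{CH} A. Corti and M. Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math. J. 103 (2000).

\bibitem{DM} B. Davison and S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).

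\bibitem{DPS} F. De Mari, C. Procesi and M. A. Shayman, \emph{Hessenberg varieties}, Trans. Amer. Math. Soc. 332 (1992).

\bibitem{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GP} M. Guay-Paquet, \emph{A second proof of the Shareshian--Wachs conjecture, by way of a new Hopf algebra}, arXiv:1601.05498.

\bibitem{Ha} M. Haiman, \emph{Hecke algebra characters and immanant conjectures}, J. Amer. Math. Soc. 6 (1993).

\bibitem{HPT} M. Harada, M. Precup and J. Tymoczko, \emph{Toward permutation bases in the equivariant cohomology rings of regular semisimple Hessenberg varieties}, arXiv:2101.03191.

\bibitem{Hi} T. Hikita, \emph{A proof of the Stanley--Stembridge conjecture}, arXiv:2410.12758.

\bibitem{Ji} Q. Jiang, \emph{On the Chow theory of Quot schemes of locally free quotients}, preprint, 2020.

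\bibitem{Ka} N. A. Karpenko, \emph{Cohomology of relative cellular spaces and of isotropic flag varieties}, St. Petersburg Math. J. 12 (2001).

\bibitem{KL} Y.-H. Kiem and D. Lee, \emph{Birational geometry of generalized Hessenberg varieties and the generalized Shareshian--Wachs conjecture}, J. Combin. Theory Ser. A 206 (2024).

\bibitem{Ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994).

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, in Homological Mirror Symmetry and Tropical Geometry, Springer, 2014.

\bibitem{Ma} D. B. Massey, \emph{The Sebastiani--Thom isomorphism in the derived category}, Compositio Math. 125 (2001).

\bibitem{MR} S. Meinhardt and M. Reineke, \emph{Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).

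\bibitem{OA} OpenAI, \emph{Elementary positivity of chromatic quasisymmetric functions}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{PS} M. Precup and E. Sommers, \emph{Perverse sheaves, nilpotent Hessenberg varieties, and the modular law}, arXiv:2201.13346.

\bibitem{Re} M. Reineke, \emph{Quiver moduli and small desingularizations of some GIT quotients}, in Representation Theory: Current Trends and Perspectives, Eur. Math. Soc., 2017.

\bibitem{SW} J. Shareshian and M. L. Wachs, \emph{Chromatic quasisymmetric functions}, Adv. Math. 295 (2016).

\bibitem{SS} R. P. Stanley and J. R. Stembridge, \emph{On immanants of Jacobi--Trudi matrices and permutations with restricted position}, J. Combin. Theory Ser. A 62 (1993).

\bibitem{Ty} J. S. Tymoczko, \emph{Permutation actions on equivariant cohomology of flag varieties}, in Toric Topology, Contemp. Math. 460, Amer. Math. Soc., 2008.

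\end{thebibliography}

\end{document}
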